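\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ver}{\mathrm{ver}}
\newcommand{\hg}{\hat g}
\newcommand{\Lie}[1]{\mathfrak{#1}}

\begin{document}

\title[Ricci-flat manifolds from minimal submanifolds]{Complete Ricci-flat manifolds from minimal submanifolds of codimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

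\begin{abstract}
We show that every nondegenerate asymptotically conical minimal submanifold $\Sigma\subset\R^n$, $n\geq5$, of codimension three is the fixed set of an isometric circle action on a family of complete Ricci-flat $(n+1)$-manifolds. The metrics collapse to $\R^n$, and Taub--NUT spaces bubble off along $\Sigma$. The submanifold need not be calibrated.

The Gauss map of $\Sigma$ gives a lower bound for the holonomy. We obtain metrics with generic holonomy in every dimension at least six, including non-supersymmetric analogues of the multi-Taub--NUT spaces in dimension six with any positive second Betti number.
\end{abstract}
\maketitle

\section{Introduction}

In this paper we construct complete Ricci-flat manifolds out of minimal submanifolds. The input is a minimal submanifold $\Sigma\subset\R^n$ of codimension three. The output is a manifold $M^{n+1}$ fibred in circles over $\R^n$, with the circles shrinking to points over $\Sigma$, together with Ricci-flat metrics $g_\e$ whose circles have length about $2\pi\e$. Transversally to $\Sigma$ the metric resembles the Taub--NUT metric.

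\begin{mtheorem}\label{thm:A}
Let $\Sigma\subset\R^n$ be a non-empty, oriented, properly embedded, asymptotically conical minimal submanifold of dimension $k=n-3\geq2$, possibly disconnected. Assume that $\Sigma$ is nondegenerate: no non-zero Jacobi field is $O(|x|^{2-k-\iota})$ for some $\iota>0$.

Then there is a simply connected $(n+1)$-manifold $M$ with a semi-free circle action, with orbit space $\R^n$ and fixed set $\Sigma$, which carries a complete invariant Ricci-flat metric $g_\e$ for every sufficiently small $\e>0$. Moreover:
\begin{enumerate}
\item $g_\e$ has bounded curvature, volume growth of order $n$, and tangent cone at infinity $\R^n$;
\item as $\e\to0$, $(M,g_\e)$ collapses to $\R^n$, and the curvature tends to zero locally uniformly away from $\Sigma$;
\item based at any point of $\Sigma$, $(M,\e^{-2}g_\e)$ converges smoothly to the product of $\R^k$ with Taub--NUT;
\item $\tilde H^j(M;\Z)\cong\tilde H^{j-2}(\Sigma;\Z)$ for all $j$.
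\end{enumerate}
\end{mtheorem}

Theorem \ref{thm:main} gives a quantitative version.

\subsubsection*{Motivation and applications}

Foscolo \cite{F} and Foscolo--Haskins--Nordstr\"om \cite{FHN} built complete $\mathrm{Spin}(7)$-- and $\mathrm G_2$--manifolds that collapse in codimension one with bounded curvature. Their circle actions have no fixed points. In \cite{F} the case of a fixed set of codimension four, along which the curvature blows up, is set aside for later treatment. There the fixed set is expected to be coassociative; in physical terms it is a D6-brane.

Calibrated submanifolds are special solutions of the minimal surface equation, just as metrics of exceptional holonomy are special solutions of the Einstein equation. Theorem \ref{thm:A} shows that the link between the two theories already exists at the level of these second-order equations, and in every dimension at least six. Whether the holonomy can be special is then a question about the tangent planes of $\Sigma$.

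To state this precisely, let $N$ be the normal bundle of $\Sigma$. For $y\in\Sigma$ put
\[
\Lie s_y=\{e_0\wedge\nu+*_{N}\nu:\nu\in N_y\}\subset\Lambda^2(\R^n\oplus\R e_0)=\Lie{so}(n+1).
\]
This is a copy of $\Lie{su}(2)$. Let $\Lie h(\Sigma)$ be the Lie algebra generated by all the $\Lie s_y$.

\begin{mtheorem}\label{thm:B}
If $\Lie h(\Sigma)=\Lie{so}(n+1)$, then $g_\e$ has holonomy $\mathrm{SO}(n+1)$ for all small $\e$. If $n=7$ and $g_\e$ has holonomy contained in $\mathrm{Spin}(7)$ along a sequence $\e\to0$, then $\Sigma$ is coassociative for a constant $\mathrm G_2$--structure on $\R^7$.
\end{mtheorem}

Even unions of affine planes give interesting metrics. The multi-Taub--NUT spaces \cite{GH}, multiplied by $\R^2$, correspond to parallel planes in $\R^5$. It turns out that planes in general position can be used as well.

\begin{mtheorem}\label{thm:C}
\begin{enumerate}
\item A generic configuration of $m\geq2$ oriented affine planes in $\R^5$ is the fixed set of a circle action on a complete simply connected Ricci-flat $6$-manifold with holonomy $\mathrm{SO}(6)$ and $b_2=m-1$.
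\item For all $p,q\geq2$, Theorem \ref{thm:A} applies to a smooth minimal hypersurface in $\R^{p+q}\subset\R^{p+q+2}$ asymptotic to the minimal cone over $S^{p-1}\times S^{q-1}$. It gives complete Ricci-flat manifolds of dimension $p+q+3$ with holonomy $\mathrm{SO}(p+q+3)$.
\end{enumerate}
\end{mtheorem}

We point out what is not proved here. We do not show that a coassociative $\Sigma$ yields holonomy $\mathrm{Spin}(7)$. Our base is always flat. Degenerate submanifolds and the case $k=1$ are not covered; we expect that these require the asymptotic cone of $\Sigma$ to move.

\subsubsection*{Taub--NUT fibrations}

Taub--NUT spaces have been glued in at points in the hyperk\"ahler setting \cite{FK3} and along complex submanifolds in the Calabi--Yau setting \cite{Li,SZ}. They also appear in the recent construction \cite{NK} of Einstein metrics with Killing spinors. The theory of $\mathrm G_2$--manifolds with a circle of finite length at infinity is developed in \cite{FHN2}. All these works rely on a parallel or Killing spinor. Complete Ricci-flat manifolds with generic holonomy and large Betti numbers were found in \cite{KRWY} by a different method, which uses a torus action of cohomogeneity two.

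The idea that bent branes should follow minimal submanifolds is familiar in physics, where it is derived by formal matched expansions; see for example \cite{EHNO}. The rigorous models for Theorem \ref{thm:A} are the gluing theorems for the Allen--Cahn equation \cite{PR,dPKW}, the Ginzburg--Landau equations \cite{Br,BdP} and the Yang--Mills--Higgs equations \cite{Ba} (see also \cite{PPS}). From the Allen--Cahn constructions we borrow the idea of cancelling the translation modes of the bubble by moving the submanifold. We know of no earlier theorem of this kind for Taub--NUT bubbles along a general minimal submanifold.

\subsubsection*{Analysis along the fixed set}

Two features of the problem need a new treatment. First, the Taub--NUT metric approaches its model only like $1/r$, so the bubble interacts with all larger scales. The resulting correction is almost constant across the bubble, and estimates of its size alone greatly overstate the force that it exerts on $\Sigma$. We therefore use a norm that also compares a tensor with its reflection in each point of $\Sigma$. Only the odd part exerts a force, and it satisfies a better estimate.

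Second, moving $\Sigma$ by a diffeomorphism appears to cost a derivative. We avoid this by writing the deformed metric as the metric induced on a graph, whose curvature involves only two derivatives of the displacement. The whole construction then reduces to one application of the contraction mapping principle.

\subsubsection*{Plan of the paper}
Section \ref{sec:approx} constructs $M$ and an approximate solution. Section \ref{sec:linear} proves the uniform linear estimate. Section \ref{sec:nonlinear} proves Theorem \ref{thm:A}, and Section \ref{sec:examples} proves Theorems \ref{thm:B} and \ref{thm:C}.

\section{Taub--NUT fibrations over minimal submanifolds}\label{sec:approx}

We write $a\lesssim b$ if $a\leq Cb$ with $C$ independent of $\e$. We fix a smooth function $\chi\colon\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. On functions and normal vector fields $\Delta=\tr\nabla^2$, while the Lichnerowicz Laplacian $\Delta_L$ has leading term $\nabla^*\nabla$. With $\beta=\delta+\frac12d\tr$, the linearised Ricci tensor satisfies
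\begin{equation}\label{eq:linRic}
\Ric'(h)+\delta^*\beta h=\tfrac12\Delta_Lh,
\end{equation}
see \cite[1.174]{Besse}. All tensors are assumed to be circle invariant.

\subsection{The Taub--NUT space}

Let $T=\C^2$, with Hopf map $z\colon T\to\R^3$ and the standard connection form $\theta$ on $T\setminus\{0\}$. The Taub--NUT metric is
\[
g_T=V|dz|^2+\e^2V^{-1}\theta^2,\qquad V=1+\frac{\e}{2|z|},\qquad \e\,d\theta=*dV.
\]
It is smooth, hyperk\"ahler and $\mathrm U(2)$--invariant. The map $j(w_1,w_2)=(-\bar w_2,\bar w_1)$ is an isometry that reverses the signs of $z$ and $\theta$. Put $s=\e+|z|$.

Our local model is $\R^k\times T$ with the metric $g_\times=|dy|^2+g_T$. It has the isometry
\[
\kappa(y,q)=(-y,jq),
\]
which acts as an involution on invariant tensors. A symmetric $2$-tensor splits into horizontal, mixed and vertical blocks. We write $u^\ver$ for the vertical block, that is, the restriction of $u$ to the fibres $\{y\}\times T$.

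For $\nu\in\R^3$ the function $\langle\nu,z\rangle$ is harmonic on $T$. Hence its Hessian
\[
Z_\nu=\nabla^2\langle\nu,z\rangle
\]
satisfies $\Delta_LZ_\nu=0$. Also $j^*Z_\nu=-Z_\nu$ and $|\nabla^mZ_\nu|\lesssim\e s^{-2-m}|\nu|$. The map $\nu\mapsto Z_\nu$ is injective, because the gradient of $\langle\nu,z\rangle$ vanishes at the origin.

\begin{lemma}\label{lem:TN}
Let $\e=1$.
\begin{enumerate}
\item Let $u$ be a symmetric $2$-tensor on $\R^k\times T$, independent of $y$, with $\nabla^mu=O(s^{-1-m})$ for $m\leq2$. Then $\int_T\langle\Delta_Lu,u\rangle\geq0$, with equality only if $u=Z_\nu$ for some $\nu$.
\item For constant vectors $B_{ij}=B_{ji}\in\R^3$ we have $\Ric'\big(-2\langle B_{ij},z\rangle dy^idy^j\big)=Z_{\tr B}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On all components except the trace-free vertical one, $\Delta_L=\nabla^*\nabla$. Using the three parallel $2$-forms, a trace-free tensor on $T$ is identified with a triple of anti-self-dual $2$-forms $\eta$, and $\Delta_L$ with the Hodge Laplacian. The quadratic form is then a positive multiple of $\sum\|d\eta\|^2_{L^2}$.

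A closed invariant anti-self-dual form is $\eta=\theta\wedge df+V{*df}$ for an invariant function $f$ on $T$, and $d\eta=0$ says that $Vf$ is harmonic on $\R^3\setminus\{0\}$. This function is $O(1/|z|)$ at the origin, and it grows sublinearly if $\eta$ decays. So $f$ is a linear combination of $1$ and $V^{-1}$, and $\eta$ lies in a one-dimensional space. The null space therefore has dimension at most three, and the $Z_\nu$ span it.

(ii) The given tensor is annihilated by $\Delta_L$ and $\delta$, and its trace is $-2\langle\tr B,z\rangle$. Apply \eqref{eq:linRic}.
\end{proof}

Put $Y_\nu=\chi(|z|/\e)Z_\nu$. By symmetry $\langle Z_\nu,Y_{\nu'}\rangle_{L^2(T)}=c_\e\langle\nu,\nu'\rangle$ with $c_\e>0$. Define $\Pi u\in\R^3$ by
\[
\langle u,Y_\nu\rangle_{L^2(T)}=c_\e\langle\Pi u,\nu\rangle.
\]
Then $\Pi Z_\nu=\nu$ and $|\Pi u|\lesssim\e\sup_{|z|\leq2\e}|u^\ver|$.

\subsection{The approximate solution}

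Let $\rho=(1+|x|^2)^{1/2}$ on $\R^n$, and let $g_E$ be the Euclidean metric. We call $\Sigma$ \emph{asymptotically conical} if, outside a compact set, it is the normal graph of a section $u$ over the cone on a closed embedded submanifold of $S^{n-1}$, where $\nabla^mu=O(\rho^{1-\iota-m})$ for some $\iota>0$ and all $m$.

The second fundamental form then satisfies $|\nabla^mA|\lesssim\rho^{-1-m}$. For some $c>0$ the map $(y,z)\mapsto y+z$ embeds the tube $\{z\in N_y:|z|<3c\rho(y)\}$ in $\R^n$. Write $D$ for the normal connection and $A_z$ for the shape operator. In the tube
\[
g_E=|(1-A_z)dy|^2+|Dz|^2.
\]

The Jacobi operator is $Jv=\Delta v+\sum\langle A_{ij},v\rangle A_{ij}$. We use the Fredholm theory of \cite{LM}, in the H\"older form given in \cite{Ma}: for $a$ outside a discrete set, $J\colon C^{2,\alpha}_a\to C^{0,\alpha}_{a-2}$ is Fredholm, and its cokernel is dual to the space of Jacobi fields that are $O(\rho^{2-k-a})$. Nondegeneracy makes $J$ surjective for all such $a>0$. We may therefore fix
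\begin{equation}\label{eq:J}
\alpha\in(0,\tfrac1{20}),\qquad\lambda=\tfrac34-\alpha,\qquad J^{-1}\colon C^{0,\alpha}_{-1-\lambda}\to C^{2,\alpha}_{1-\lambda},
\end{equation}
where $J^{-1}$ is a bounded right inverse. Note that $\lambda>7/10$.

By the Thom isomorphism $H^2(\R^n\setminus\Sigma)\cong H^0(\Sigma)$. So there is a unique circle bundle over $\R^n\setminus\Sigma$ that restricts to the Hopf bundle on each oriented linking sphere. The Gysin sequence of the sphere bundle of $N$ shows that, near $\Sigma$, it is the complement of the zero section in the spinor bundle of a $\mathrm{Spin}^c(3)=\mathrm U(2)$ structure on $N$. Adding the zero section gives a smooth manifold $M$ and a proper map $\pi\colon M\to\R^n$. Over the tube, $M$ is a bundle over $\Sigma$ whose fibres are balls in $T$.

Choose a $\mathrm U(2)$--connection lifting $D$. It makes $\theta$ a connection form over the tube, and we extend $\theta$ to all of $M\setminus\Sigma$. Since $\Sigma$ is conical at infinity, we can arrange that the $m$-th derivatives of the $\mathrm U(2)$--curvature are $O(\rho^{-2-m})$, and that the same holds for $d\theta$ outside $\{|z|<c\rho/2\}$. Let $\chi_0=\chi(|z|/c\rho(y))$, extended by zero, and define
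\begin{equation}\label{eq:ghat}
\hg=\pi^*g_E+\chi_0(V-1)|Dz|^2+\e^2\big(1+\chi_0(V^{-1}-1)\big)\theta^2.
\end{equation}
Where $\chi_0=1$ this is the sum of $|(1-A_z)dy|^2$ and the fibre metric $g_T$. So $\hg$ is a smooth complete metric.

The constructions of the previous subsection apply fibrewise. A normal field $v$ gives tensors $Z_v$ and $Y_v$, extended by zero on horizontal vectors, and a tensor $h$ gives a normal field $\Pi h$. We put
\[
s=\e+\chi_0|z|+(1-\chi_0)\rho,\qquad\tau=\e/\rho.
\]

For a tensor $S$, let $|S|_m(p)$ be its scale-invariant $C^{m,\alpha}$ norm on a ball about $p$ whose radius is a small multiple of $s(p)$. Where $s\gg\e$ we compute on the cover that unwraps the circle. After rescaling, these balls have uniformly bounded geometry, so the Schauder estimates on them are uniform.

For $y_0\in\Sigma$, normal coordinates on $\Sigma$ and a radial gauge give a chart
\[
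\psi=\psi_{y_0}\colon\{|y|,|z|<c'\rho(y_0)\}\subset\R^k\times T\longrightarrow M.
\]
We take $c'$ so small that $\chi_0=1$ on its image. The chart maps fibres isometrically to fibres. In it we write $r=|y|+s$.

\subsection{Moving the fixed set}

For a normal field $v$ let $\tilde v(y+z)=\chi_0v(y)$, a vector field on $\R^n$. Regard $x=\pi$ as a map $M\to\R^n$, and put
\[
X=x+\tilde v(x),\qquad G(v)=dX\cdot dX-dx\cdot dx.
\]
Adding $G(v)$ to $\hg$ replaces the flat background by its pull-back under a map that carries $\Sigma$ to the graph of $v$.

The following observation will be used twice. The second derivatives of a metric enter its curvature through
\[
\partial_j\partial_kg_{il}+\partial_i\partial_lg_{jk}-\partial_i\partial_kg_{jl}-\partial_j\partial_lg_{ik}.
\]
For the term $dX\cdot dX$ the third derivatives of $X$ cancel in this expression, as in the Gauss equation. Hence:
\begin{equation}\label{eq:graph}
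\text{the curvature of }\hg+G(v)+h\text{ involves at most two derivatives of }\tilde v.
\end{equation}

Let $\dot G(v)=2\,dx\cdot d\tilde v$ be the linear part of $G(v)$. Let $[v]$ denote the scale-invariant $C^{2,\alpha}$ norm of $v/\rho$ on the part of $\Sigma$ within distance comparable to $\rho$ of the point considered.

\begin{prop}\label{prop:approx}
For every $m$:
\begin{enumerate}
\item $|\psi^*\hg-g_\times|_m\lesssim r/\rho$;
\item $|\Rm(\hg)|_m\lesssim\e s^{-3}$, $\ |\Delta_{\hg}x|\lesssim\e s^{-1}\rho^{-1}$ and $|\Ric(\hg)|_m\lesssim\e s^{-1}\rho^{-2}$;
\item $\Ric'_{\hg}(\dot G(v))=\chi_0Z_{Jv}+E(v)$, where
\[
s^2|E(v)|_0\lesssim\tau[v],\qquad s^2|E(v)^\ver|_0\lesssim\tau\frac s\rho[v]\quad\text{in the charts }\psi.
\]
\end{enumerate}
\end{prop}

\begin{proof}
In a chart, the metric of $\Sigma$ is $\delta_{ij}+O(|y|^2/\rho^2)$ and the connection form is $O(|y|/\rho^2)$. The Killing fields of $\mathrm U(2)$ on $T$ have length $O(s)$. This gives (i).

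Where $s$ is comparable to $\rho$, the metric $\hg$ is locally an $O(\tau)$ perturbation of the flat metric $g_E+dx_0^2$, at scale $\rho$ and with all derivatives. For this flat metric $\dot G(v)$ is a Lie derivative. So (ii) and (iii) hold there.

At any other point $p$, use the chart centred at the foot point of $p$ and rescale by $s(p)^{-1}$. Put
\[
a=\e/s(p),\qquad b=s(p)/\rho(p).
\]
The parameter $b$ records how much the data on $\Sigma$ have been dilated. The rescaled metric near $p$ depends smoothly on $(a,b)$, with bounds independent of the foot point. After unwrapping the circle it is smooth up to $a=0$, where it is flat and $x$ is affine. At $b=0$ it is the product metric, and $x=(y,z)$ is harmonic. Hence in rescaled terms $\Rm=O(a)$ and $\Delta x=O(ab)$.

The term of first order in $b$ is $-2\langle A_{ij},z\rangle dy^idy^j$. Since $\tr A=0$, Lemma \ref{lem:TN}(ii) shows that it contributes nothing to the Ricci tensor. By Taylor's theorem $\Ric=O(ab^2)$. Undoing the rescaling gives (ii).

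By \eqref{eq:graph}, $E$ is a linear differential operator of order two in $v$. So for (iii) it is enough to estimate its coefficients, and we may assume $|D^mv|\lesssim\rho^{1-m}$ for all $m$. The rescaled $E(v)$ is then smooth in $(a,b)$ and vanishes at $a=0$.

Let $W$ be the horizontal lift of $-\sum\langle z,D_iv\rangle e_i$, where $e_i$ is an orthonormal frame of $\Sigma$. We have $\Ric'(\mathcal L_W\hg)=\mathcal L_W\Ric(\hg)=O(ab^2)$, so we may replace $\dot G(v)$ by $\dot G(v)+\mathcal L_W\hg$. Now
\begin{align*}
\dot G(v)&=-2A_v+A_zA_v+A_vA_z+2\langle Dz,Dv\rangle,\\
\mathcal L_W\hg&=-2\langle Dz,Dv\rangle-2\langle z,D^2v\rangle_{\rm sym}+4\langle Dz,Dv\circ A_z\rangle+O(b^2).
\end{align*}
Up to $O(b^2)$, the metric $\hg+\sigma(\dot G(v)+\mathcal L_W\hg)$ is therefore the sum of three terms:
\begin{itemize}
\item $g_{ij}(y)dy^idy^j+g_T$, with $(g_{ij})=1-2\sigma A_v$;
\item $-2\langle B_{ij},z\rangle dy^idy^j$, with $\langle B,z\rangle=A_z+\sigma\big(\langle z,D^2v\rangle_{\rm sym}-\frac12(A_zA_v+A_vA_z)\big)$;
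\item a mixed term, linear in $z$ and of order $b$.
\end{itemize}
The first is Ricci-flat to first order in $b$. To this order the third contributes only to the mixed block of $\Ric$, by the symmetry $y\mapsto-y$. By Lemma \ref{lem:TN}(ii) the second contributes $Z_H$ with $H=g^{ij}B_{ij}$, and
\[
\partial_\sigma\big|_{\sigma=0}\langle H,z\rangle=\langle\Delta v,z\rangle-\tr(A_zA_v)+2\tr(A_zA_v)=\langle Jv,z\rangle.
\]
So $E(v)=O(ab)$ and $E(v)^\ver=O(ab^2)$ in rescaled terms. This is (iii).
\end{proof}

\section{Analysis along the fixed set}\label{sec:linear}

\subsection{Weighted Banach spaces}

Fix $\delta=\frac1{20}$, $\gamma=\frac45$ and $\gamma'=\frac12$. Define a weight on $M$, and two weights in each chart, by
\[
w=\tau(\rho/s)^\delta,\qquad\omega_\gamma=w\,(r/\rho)^\gamma,\qquad\omega_{\gamma'}=w\,(r/\rho)^{\gamma'}.
\]
Since $\e\leq s\leq r\lesssim\rho$ and $\gamma-\delta=\frac34$, we have
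\begin{equation}\label{eq:weights}
\tau\lesssim w\lesssim\tau^{19/20},\qquad\omega_\gamma\gtrsim\tau(s/\rho)^{3/4},\qquad\omega_{\gamma'}\gtrsim\tau^{29/20},\qquad\frac r\rho w\lesssim\omega_\gamma\lesssim\omega_{\gamma'}\lesssim w.
\end{equation}

\begin{definition}
For a symmetric $2$-tensor $h$ and $y_0\in\Sigma$, put $h^{y_0}=\psi^*h-\kappa^*\psi^*h$. Let $\mathcal X$ be the Banach space of invariant symmetric $2$-tensors with finite norm
\[
\|h\|=\sup_M\frac{|h|_2}{w}+\sup_{y_0}\sup\left(\frac{|h^{y_0}|_2}{\omega_{\gamma'}}+\frac{|(h^{y_0})^\ver|_2}{\omega_\gamma}\right),
\]
where the inner supremum is over the chart. Define $\mathcal X_*$ and $\|\cdot\|_*$ in the same way, with $s^2|\cdot|_0$ in place of $|\cdot|_2$.
\end{definition}

The normal field $\mu(h)=\e^{-2}\Pi h$ will measure the force on the fixed set.

\begin{lemma}\label{lem:mu}
We have $|\mu(h)|+\e|D\mu(h)|\lesssim\rho^{-1}\tau^{3/4}\|h\|$. Consequently
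\begin{gather}
\|\mu(h)\|_{C^{0,\alpha}_{-1-\lambda}}\lesssim\e^\lambda\|h\|,\label{eq:mu}\\
s^2\big(|Y_{\mu(h)}|_0+|\chi_0Z_{\mu(h)}|_0\big)\lesssim(\e/s)^\lambda(s/\rho)^\gamma\,w\,\|h\|.\label{eq:penalty}
\end{gather}
\end{lemma}

\begin{proof}
Since $j^*Y_\nu=-Y_\nu$, in the chart at $y_0$ we have
\[
\e^{-2}\Pi(h^{y_0})(y)=\mu(y)+\mu(-y).
\]
Where $r\lesssim\e$ we have $\omega_\gamma\lesssim\tau^{7/4}$. Evaluate this identity and its second derivatives at $y=0$. We find that $|\mu(y_0)|$, and $\e^2$ times the second derivative of $\mu$ along any geodesic through $y_0$, are $\lesssim\rho^{-1}\tau^{3/4}\|h\|$. This holds for every $y_0$, so interpolation bounds $D\mu$.

It follows that the scale-invariant $C^{0,\alpha}$ norm of $\mu$ at any scale $\ell$ with $\e\lesssim\ell\lesssim\rho$ is $\lesssim(\ell/\e)^\alpha\rho^{-1}\tau^{3/4}\|h\|$. Taking $\ell=\rho$ gives \eqref{eq:mu}, and taking $\ell=s$ gives \eqref{eq:penalty}.
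\end{proof}

The operator we must invert is
\[
Ph=\Delta_Lh+\chi_0Z_{\mu(h)}.
\]
We join it to $\nabla^*\nabla$ through the operators
\[
P_{\sigma,t}h=L_\sigma h+\sigma\big((1-t)Y_{\mu(h)}+t\chi_0Z_{\mu(h)}\big),\qquad L_\sigma=(1-\sigma)\nabla^*\nabla+\sigma\Delta_L,
\]
where $(\sigma,t)$ ranges over the path $[0,1]\times\{0\}\cup\{1\}\times[0,1]$.

Let $P^\times_{\sigma,t}$ be the corresponding operator on $\R^k\times T$, with $\chi_0=1$. It commutes with $\kappa^*$ and with taking the vertical block. By Proposition \ref{prop:approx}(i) and \eqref{eq:penalty},
\begin{equation}\label{eq:compare}
s^2\big|(P_{\sigma,t}h)^{y_0}-P^\times_{\sigma,t}(h^{y_0})\big|_0\lesssim\frac r\rho\,w\,\|h\|.
\end{equation}
Together with \eqref{eq:weights} and \eqref{eq:penalty}, this shows that $P_{\sigma,t}\colon\mathcal X\to\mathcal X_*$ is uniformly bounded and depends continuously on $(\sigma,t)$.

\subsection{A maximum principle}

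\begin{lemma}\label{lem:max}
There is $\Lambda>0$ such that, for small $\e$ and $p\in\{1,2\}$, the function $b_p=\rho^{-p}\big(\Lambda+(\rho/s)^\delta\big)$ satisfies $-\Delta b_p\gtrsim s^{-2}b_p$. If $S$ is a $C^2$ tensor with $|S|/b_p$ bounded, then
\[
\sup\frac{|S|}{b_p}\lesssim\sup\frac{s^2|\nabla^*\nabla S|}{b_p}.
\]
The same holds for any metric $g$ with $|g-\hg|_1$ sufficiently small.
\end{lemma}

Note that $\e b_1$ is comparable to $w$.

\begin{proof}
On $T$ we have $\Delta=V^{-1}\Delta_{\R^3}$ on invariant functions, which gives $-\Delta s^{-\delta}\geq\delta(1-\delta)s^{-\delta-2}$. By Proposition \ref{prop:approx}(i) there is $c_1>0$ such that
\[
-\Delta(\rho^{\delta-p}s^{-\delta})\gtrsim\rho^{\delta-p}s^{-\delta-2}\qquad\text{where }s\leq c_1\rho.
\]
Elsewhere this Laplacian is $O(\rho^{-p-2})$. By Proposition \ref{prop:approx}(ii),
\[
-\Delta\rho^{-p}\geq\rho^{-p-2}\big(p(n-2-p)-C\e/s\big),
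\]
and $p(n-2-p)>0$ because $n\geq5$. Choose $\Lambda$ large enough to handle the region $s\geq c_1\rho$, and then take $\e$ small. This proves the first claim.

Put $u=|S|/b_p$ and let $K$ be the supremum on the right-hand side. Where $S\neq0$, Kato's inequality gives
\[
s^2\big(\Delta u+2\langle\nabla\log b_p,\nabla u\rangle\big)\geq c_2u-K
\]
with $c_2>0$. The function $\log\rho$ is proper, and $s|\nabla\log\rho|$, $s^2|\Delta\log\rho|$ and $s|\nabla\log b_p|$ are bounded. So at a maximum of $u-\iota\log\rho$ we have $c_2u\leq K+C\iota$. Let $\iota\to0$.

All the inequalities used survive a small change of the metric in the norm $|\cdot|_1$.
\end{proof}

\subsection{A Liouville theorem}

\begin{lemma}\label{lem:Liouville}
Let $\e=1$ and suppose $P^\times_{\sigma,t}u=0$ on $\R^k\times T$. Assume either that $|u|\lesssim s^{-\delta}$, or that $\kappa^*u=-u$ and $|u|\lesssim r^\gamma s^{-\delta}$. Then $u=0$.
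\end{lemma}

\begin{proof}
Write $Y^t=(1-t)Y+tZ$. The equation reads $L_\sigma u=-\sigma Y^t_{\Pi u}$.

\emph{Step 1: $u$ is independent of $y$.} By Lemma \ref{lem:TN}(i), the restriction $L^T_\sigma$ of $L_\sigma$ to tensors independent of $y$ is a non-negative self-adjoint operator on $L^2(T)$. So $B(\xi)=(L^T_\sigma+|\xi|^2)^{-1}$ is a smooth family of positive operators for $\xi\in\R^k\setminus\{0\}$.

Let $\phi$ be a Schwartz function on $\R^k$ with $\hat\phi\in C_c^\infty(\R^k\setminus\{0\})$. Put $u_\phi=\phi*u$ and $m=\Pi u_\phi$. Since $Y^t_\nu\in L^2(T)$, we can apply the Fourier multiplier $B$ and define
\[
u'=u_\phi+\sigma B(Y^t_m).
\]
Then $L_\sigma u'=0$. By elliptic estimates on unit balls, $|u'|\lesssim r^N$ for some $N$.

Derivatives in $y$ commute with $L_\sigma$, so interior estimates at scale $s$ give $|\Delta_y^lu'|\lesssim r^Ns^{-2l}$ for every $l$. The frequencies of $u'$ lie in a compact subset of $\R^k\setminus\{0\}$. Hence $u'$ is the convolution in $y$ of $\Delta_y^lu'$ with a Schwartz function. For large $l$ this shows that $u'$ is an $L^2(T)$-valued function of $y$ of polynomial growth. Applying $B$ to $L_\sigma u'=0$ gives $u'=0$.

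Now apply $\Pi$ to obtain $(1+\sigma\Pi B(\xi)Y^t)\hat m=0$. The matrix $\Pi B(\xi)Y$ is positive definite. If $t>0$, then $\sigma=1$ and $\Pi B(\xi)Z=|\xi|^{-2}$. So $m=0$, and hence $u_\phi=0$.

Since $\phi$ was arbitrary, $u$ is a polynomial in $y$. It grows sublinearly in $y$, so it is independent of $y$.

\emph{Step 2: $u$ vanishes.} We now have $|u|\lesssim s^{3/4}$, and $m=\Pi u$ is constant. If $t>0$, pair the equation with $Z_m$ on $\{s\leq R\}$. The boundary terms are $O(R^{-1/4})$, so $\langle Y^t_m,Z_m\rangle_{L^2}=0$ and $m=0$. Thus $L_\sigma u=0$ for large $s$ in all cases.

In the orthonormal coframe $(dy,V^{1/2}dz,V^{-1/2}\theta)$, the components of $u$ are functions of $z$ that satisfy
\[
\Delta_{\R^3}u=O(s^{-2}|\nabla u|+s^{-3}|u|)
\]
for large $s$. So if $u=O(s^a)$ with $-1<a<1$ and $a\neq0$, then $u$ is a constant plus $O(s^{a-1}+s^{-1})$. The constant vanishes. Under the first hypothesis this is because $u$ decays, and under the second because the components of $u$ are odd in $z$. After at most two such steps $u=O(s^{-1})$, with corresponding bounds on its derivatives.

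Pairing the equation with $u$ now gives
\[
(1-\sigma)\int_T|\nabla u|^2+\sigma\int_T\langle\Delta_Lu,u\rangle+\sigma c_1|m|^2=0,
\]
where $c_1$ is the constant $c_\e$ at $\e=1$. If $\sigma<1$, then $u$ is parallel and hence zero. If $\sigma=1$, then Lemma \ref{lem:TN}(i) gives $u=Z_\nu$, and $\nu=\Pi u=m=0$.
\end{proof}

\subsection{The uniform inverse}

\begin{prop}\label{prop:inverse}
For small $\e$, the operator $P\colon\mathcal X\to\mathcal X_*$ is an isomorphism and $\|P^{-1}\|\lesssim1$.
\end{prop}

\begin{proof}
We first prove that $\|h\|\lesssim\|P_{\sigma,t}h\|_*$, uniformly in $(\sigma,t)$. If this fails, there are $\e_i\to0$, convergent parameters $(\sigma_i,t_i)$ and tensors $h_i$ with $\|h_i\|=1$ and $\|P_{\sigma_i,t_i}h_i\|_*\to0$. We pass to subsequences freely and mostly omit the index.

\emph{Step 1: $\sup|h|_2/w\to0$.} By \eqref{eq:penalty}, the terms involving $\mu(h)$ are $O(\tau^\lambda ws^{-2})$. Also $|(L_\sigma-\nabla^*\nabla)h|\lesssim\e s^{-3}|h|$. Lemma \ref{lem:max} therefore gives
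\[
\sup\frac{|h|}w\lesssim o(1)+\sup\frac\e s\,\frac{|h|}w.
\]
Suppose that the left-hand side does not tend to zero. Then there are points $p_i$ at which $s/\e$ is bounded and $|h|/w$ is bounded below. Rescale by $\e^{-1}$ around $p_i$ and divide $h$ by $w(p_i)$. In the limit we get a non-zero solution of $P^\times_{\sigma,t}u=0$ with $|u|\lesssim s^{-\delta}$, which contradicts Lemma \ref{lem:Liouville}. So $\sup|h|/w\to0$, and the Schauder estimates complete this step.

\emph{Step 2: the reflection terms tend to zero.} Otherwise there are charts and points $p_i$ in them at which $|u_i|_2/\omega_\eta$ is bounded below, where either $(u_i,\eta)=(h^{y_0},\gamma')$ or $(u_i,\eta)=((h^{y_0})^\ver,\gamma)$. Let $s_i,r_i,\rho_i$ be the values of $s,r,\rho$ at $p_i$. By Step 1, $r_i/\rho_i\to0$.

Rescale by $s_i^{-1}$ and divide $u_i$ by $\omega_\eta(p_i)$. Then $|u_i|_2\lesssim(r/r_i)^\eta(s_i/s)^\delta$. The error in \eqref{eq:compare} is $O((r/\rho)^{1-\eta}\omega_\eta)$, so $P^\times_{\sigma,t}u_i\to0$ locally in $C^{0,\alpha}$. We choose the origin of $\R^k$ as follows.
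\begin{itemize}
\item If $r_i/s_i$ is bounded, we keep the origin. The limit $u$ satisfies $\kappa^*u=-u$ and $|u|\lesssim r^\eta s^{-\delta}$.
\item If $r_i/s_i\to\infty$, we move the origin to the $y$-coordinate of $p_i$. The limit satisfies $|u|\lesssim s^{-\delta}$.
\end{itemize}

If $s_i/\e_i$ is bounded, the limit lives on $\R^k\times T$ and vanishes by Lemma \ref{lem:Liouville}.

If $s_i/\e_i\to\infty$, the terms involving $\mu$ tend to zero by \eqref{eq:penalty}. The components of $u$ are then harmonic functions on $\R^k\times(\R^3\setminus\{0\})$. They extend harmonically across $z=0$ because $\delta<1$. Their averages over balls of radius $R$ about the origin are $O(R^{\eta-\delta})$ in the first case and $O(R^{-\delta})$ in the second. So they are constant, and they vanish by oddness or by decay.

In every case $u_i\to0$ locally uniformly. When $s_i/\e_i$ is bounded, $\Pi u_i$ is bounded in $C^2$ and so tends to zero in $C^{0,\alpha}$. The Schauder estimates now give $|u_i|_2(p_i)\to0$, which is a contradiction.

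Steps 1 and 2 contradict $\|h_i\|=1$. This proves the a priori estimate.

\emph{Step 3: surjectivity.} By the method of continuity it is enough to treat $P_{0,0}=\nabla^*\nabla$, with $\e$ fixed. Suppose first that $f\in\mathcal X_*$ has compact support. Solve $\nabla^*\nabla h=f$ with Dirichlet conditions on an exhaustion of $M$ by invariant domains. Using the barrier $b_2$ and the Schauder estimates, we obtain in the limit a solution with
\[
|h|_2\leq C_\e b_2\leq C'_\e\,w/\rho.
\]
Since $\omega_\gamma\gtrsim w\tau^\gamma$, this solution lies in $\mathcal X$.

For general $f\in\mathcal X_*$, the tensors $\chi(\rho/R)f$ are bounded in $\mathcal X_*$ uniformly in $R$, by the last inequalities in \eqref{eq:weights}. The a priori estimate bounds the corresponding solutions in $\mathcal X$. A subsequence converges locally to a solution in $\mathcal X$.
\end{proof}

\section{Highly collapsed Ricci-flat metrics}\label{sec:nonlinear}

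For $h\in\mathcal X$ define
\[
v(h)=\tfrac12J^{-1}\mu(h),\qquad g=\hg+G(v(h))+h,\qquad F(h)=\Ric(g)+\delta_g^*\beta_{\hg}h.
\]
By \eqref{eq:J} and \eqref{eq:mu},
\begin{equation}\label{eq:v}
[v(h)]\lesssim\tau^\lambda\|h\|.
\end{equation}
So $g$ is a metric if $h$ lies in a fixed ball of $\mathcal X$ and $\e$ is small. By \eqref{eq:linRic} and Proposition \ref{prop:approx}(iii),
\begin{equation}\label{eq:expand}
F(h)=\Ric(\hg)+\tfrac12Ph+E(v(h))+\mathcal N(h),
\end{equation}
where $\mathcal N$ collects the terms of order at least two in $h$ and $v$.

\begin{lemma}\label{lem:nonlinear}
We have $\|\Ric(\hg)\|_*\lesssim1$ and $\|E(v(h))\|_*\lesssim\e^{1/4}\|h\|$. For each $R$ and all sufficiently small $\e$,
\[
\|\mathcal N(h_1)-\mathcal N(h_2)\|_*\leq C_R\,\e^{2/5}\|h_1-h_2\|\qquad\text{whenever }\|h_1\|,\|h_2\|\leq R.
\]
\end{lemma}

\begin{proof}
Proposition \ref{prop:approx} and \eqref{eq:v} give
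\[
s^2|\Ric(\hg)|_0\lesssim\tau\frac s\rho,\qquad s^2|E|_0\lesssim\tau^{1+\lambda}\|h\|,\qquad s^2|E^\ver|_0\lesssim\tau^{1+\lambda}\frac s\rho\|h\|.
\]
The first two claims follow from \eqref{eq:weights}, since $\lambda-\frac9{20}>\frac14$.

For the last claim, work in local coordinates rescaled by $s^{-1}$. By \eqref{eq:graph} we can write $s^2\mathcal N=Q(\Theta,\zeta)$ for a smooth function $Q$ that vanishes to second order at $\zeta=0$. Here $\Theta$ consists of the $2$-jet of $\hg$ and the first two derivatives of $x$, and is uniformly bounded with all derivatives. The variable $\zeta$ consists of the $2$-jet of $h$ together with $(\nabla\tilde v,s\nabla^2\tilde v)\circ x$. It is linear in $h$, and $|\zeta|_0\lesssim\tau^\lambda\|h\|$. Therefore
\[
s^2|\mathcal N(h_1)-\mathcal N(h_2)|_0\leq C_R\,\tau^{2\lambda}\|h_1-h_2\|\leq C_R'\,\tau^{2\lambda-1}w\,\|h_1-h_2\|.
\]

Now work in the chart at $y_0$. The tensor $\kappa^*\mathcal N$ is given by the same function $Q$, evaluated on the reflected data
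\[
\kappa^*\hg,\qquad\kappa^*h,\qquad 2y_0-x\circ\kappa,\qquad-\tilde v(2y_0-\,\cdot\,).
\]
Indeed, these data replace $X$ by $2y_0-X\circ\kappa$, and so replace $dX\cdot dX$ by its pull-back under $\kappa$. Denote their jets by $\Theta^\kappa$ and $\zeta^\kappa$.

By Proposition \ref{prop:approx}(i) and the expansion $x=y_0+(y,z)+O(r^2/\rho)$, we have $|\Theta-\Theta^\kappa|_0\lesssim r/\rho$. By the definition of the norm and \eqref{eq:v},
\[
|\zeta-\zeta^\kappa|_0\lesssim\Big(\omega_{\gamma'}+\tau^\lambda\frac r\rho\Big)\|h\|.
\]
Taylor's theorem for $Q$ now gives
\[
s^2\big|(\mathcal N(h_1)-\mathcal N(h_2))^{y_0}\big|_0\leq C_R\,\tau^\lambda\Big(\omega_{\gamma'}+\tau^\lambda\frac r\rho\Big)\|h_1-h_2\|.
\]
Since $r\geq\e$, we have
\[
\tau^\lambda\Big(\omega_{\gamma'}+\tau^\lambda\frac r\rho\Big)\lesssim\big(\tau^{\lambda-3/10}+\tau^{2\lambda-1}\big)\,\omega_\gamma.
\]
Both exponents exceed $2/5$, and $\tau\leq\e$.
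\end{proof}

\begin{theorem}\label{thm:main}
Let $\Sigma$ be as in Theorem \ref{thm:A}. For all sufficiently small $\e>0$ there is a smooth invariant Ricci-flat metric $g_\e$ on $M$ such that
\begin{equation}\label{eq:final}
|g_\e-\hg|_1+s^2|\Rm(g_\e)-\Rm(\hg)|\lesssim(\e/\rho)^{7/10}.
\end{equation}
\end{theorem}

\begin{proof}
By Proposition \ref{prop:inverse} and Lemma \ref{lem:nonlinear}, for a suitable fixed $R$ and small $\e$ the map
\[
h\longmapsto-2P^{-1}\big(\Ric(\hg)+E(v(h))+\mathcal N(h)\big)
\]
is a contraction of the ball of radius $R$ in $\mathcal X$. By \eqref{eq:expand} its fixed point solves $F(h)=0$. The estimate \eqref{eq:final} for the corresponding metric $g$ follows from \eqref{eq:v} and \eqref{eq:graph}.

For given $v$ the equation $F=0$ is elliptic in $h$, since its principal part is close to that of $\frac12\nabla^*\nabla$. The equation $2Jv=\mu(h)$ shows that $v$ always has two more derivatives than $h$. Bootstrapping shows that $h$ and $v$ are smooth.

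It remains to remove the gauge term. Put $W=\beta_{\hg}h$, so that $\Ric(g)=-\delta^*_gW$. The contracted Bianchi identity gives
\[
\nabla^*\nabla W=\Ric(g)(W)
\]
with respect to $g$. We have $|W|\lesssim w/s\leq C_\e b_1$ and $s^2|\Ric(g)|\lesssim w\lesssim\e^{19/20}$. Lemma \ref{lem:max}, applied to $g$, yields
\[
\sup\frac{|W|}{b_1}\lesssim\e^{19/20}\sup\frac{|W|}{b_1}.
\]
So $W=0$ for small $\e$, and $g_\e=g$ is Ricci-flat.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Completeness and statements (i)--(iii) follow from \eqref{eq:ghat}, Proposition \ref{prop:approx} and \eqref{eq:final}. In (iii) the convergence is first obtained in $C^{1,\alpha}$. It is smooth in harmonic coordinates because the metrics are Ricci-flat.

The complement $\R^n\setminus\Sigma$ is simply connected. So $\pi_1(M)$ is generated by a circle orbit, and orbits near $\Sigma$ are contractible. Finally, consider the Smith--Gysin sequence \cite[Chapter III]{Bredon}
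\[
H^j(\R^n,\Sigma)\to H^j(M)\to H^{j-1}(\R^n,\Sigma)\oplus H^j(\Sigma)\to H^{j+1}(\R^n,\Sigma).
\]
On $H^j(\Sigma)$ the last map is the coboundary. It is always surjective, and it is bijective for $j>0$. Hence $H^j(M)\cong H^{j-1}(\R^n,\Sigma)\cong\tilde H^{j-2}(\Sigma)$ for $j>0$.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Holonomy}

Away from $\Sigma$, rescale the normal part of $dx$ and the form $e_0=\e\theta$ as in \eqref{eq:ghat}. This identifies each tangent space of $(M,\hg)$ isometrically with $\R^n\oplus\R e_0$. Fix a base point $p\in M\setminus\Sigma$.

\begin{lemma}\label{lem:hol}
Every element of $\Lie s_y$ is the limit, as $\e\to0$, of elements of the holonomy algebra of $g_\e$ at $p$.
\end{lemma}

\begin{proof}
The parallel $2$-forms on $T$ are $e_0\wedge\nu-*\nu$ in our coframe. The curvature operator of $T$ acts on the complementary space $\{e_0\wedge\nu+*\nu\}$, with eigenvalues a non-zero multiple of $(2,-1,-1)$. So its image is exactly that space. By \eqref{eq:final}, at a point over $y$ with $|z|=\e$, every element of $\Lie s_y$ is a limit of curvature endomorphisms of $g_\e$.

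Transport these along the normal ray to $|z|=c\rho(y)$, and then along a fixed path in $M\setminus\Sigma$ to $p$. Along the ray, $\hg$ has the form $d\ell^2+g_\ell$, where the metrics $g_\ell$ are diagonal in a fixed frame. The normalised frame is therefore $\hg$--parallel, and so is our identification. By \eqref{eq:final}, the difference between the connections of $g_\e$ and $\hg$ integrates along the ray to $O(\e^{7/10}|\log\e|)$. Along the fixed path the connection forms of $g_\e$ tend to zero. So the total parallel transport tends to the identity, and the Ambrose--Singer theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Suppose $\Lie h(\Sigma)=\Lie{so}(n+1)$. Then finitely many elements of the $\Lie s_y$ generate this algebra, and generating it is an open condition. The first claim follows from Lemma \ref{lem:hol}.

For the second, the parallel Cayley forms at $p$ subconverge to a Cayley form $\Phi$ on $\R^7\oplus\R e_0$. By Lemma \ref{lem:hol} its stabiliser $\Lie{spin}(7)$ contains every $\Lie s_y$. The elements $\eta$ of $\Lie{spin}(7)$ satisfy $*(\Phi\wedge\eta)=\pm\eta$, with a fixed sign. For $\eta\in\Lie s_y$ we have $\eta\wedge\eta=|\eta|^2e_0\wedge\mathrm{vol}_{N_y}$. Computing $\Phi\wedge\eta\wedge\eta$ in two ways gives $\Phi(T_y\Sigma)=\pm1$, with a sign independent of $y$. Write $\Phi=e_0\wedge\varphi+\psi$. Since $T_y\Sigma$ is orthogonal to $e_0$, the submanifold $\Sigma$ is calibrated by $\pm\psi$, and so it is coassociative.
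\end{proof}

\subsection{Planes in general position}

\begin{proof}[Proof of Theorem \ref{thm:C}(i)]
Generic affine planes in $\R^5$ are disjoint, and their direction planes meet only at the origin. Their union is therefore embedded and asymptotically conical. Its Jacobi fields are harmonic, so they cannot decay. Theorem \ref{thm:A} applies and gives $b_2=m-1$.

It remains to show that two generic oriented planes, with directions $P_1$ and $P_2$, generate $\Lie{so}(6)=\Lie{su}(4)$. The algebra $\Lie s_i$ attached to $P_i$ acts on the half-spinors $\C^4$ as the standard representation on a plane $E_i$, and trivially on $E_i^\perp$. Reversing the orientation of $P_i$ exchanges $E_i$ and $E_i^\perp$.

Thus $E_1+E_2=\C^4$ for the pair $(P,-P)$, and $E_1\not\perp E_2$ for the pair $(P,P)$. By analyticity both conditions hold for a generic pair. An invariant subspace, or its orthogonal complement, contains $E_1$. By these two conditions it is then all of $\C^4$. So the generated algebra acts irreducibly.

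The proper irreducible subalgebras of $\Lie{su}(4)$ are $\Lie{su}(2)$, $\Lie{so}(4)$ and $\Lie{sp}(2)$. The first two contain no subalgebra acting as $\Lie s_1$ does. The third is $\Lie{so}(5)$ and fixes a non-zero vector in $\R^6$. Such a vector would lie in $P_1\cap P_2=0$. So $\Lie h(\Sigma)=\Lie{so}(6)$, and Theorem \ref{thm:B} applies.
\end{proof}

\subsection{Minimal hypersurfaces}

\begin{proof}[Proof of Theorem \ref{thm:C}(ii)]
For $p,q\geq2$ there is a smooth properly embedded $\mathrm O(p)\times\mathrm O(q)$--invariant minimal hypersurface $\Sigma\cong S^{p-1}\times\R^q$ in $\R^{p+q}$. It is asymptotic at a polynomial rate to the minimal cone over $S^{p-1}\times S^{q-1}$; see \cite{Mazet} and the references there. Here $k=p+q-1$. In $\R^{p+q+2}$ the two additional components of a Jacobi field are harmonic functions, so they vanish if they decay. We must treat the component normal to $\Sigma$ in $\R^{p+q}$.

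Let $(a(t),b(t))$ be the profile curve, with $(a',b')=(\cos\phi,\sin\phi)$, $b(0)=0$ and $\phi(0)=\pi/2$. Minimality reads
\[
\phi'=(q-1)\frac{\cos\phi}b-(p-1)\frac{\sin\phi}a,
\]
and this forces $0<\phi<\pi/2$ for $t>0$.

Expand a Jacobi field in spherical harmonics of bidegree $(l,l')$. Translations give the positive radial solutions $u=\sin\phi$ in bidegree $(1,0)$ and $u=\cos\phi$ in bidegree $(0,1)$. Both tend to positive constants. Let $f$ be a regular radial solution in any bidegree other than $(0,0)$. Its equation has a potential at least as large as that for one of these two functions $u$. By Sturm comparison $|f/u|$ is non-decreasing, so $f$ cannot decay unless it vanishes.

In bidegree $(0,0)$ the equation is asymptotically of Euler type, with exponents the roots of $\xi^2+(k-2)\xi+(k-1)=0$. Both roots have negative real part and their sum is $2-k$. So both real parts exceed $2-k$, and no non-zero solution is $O(\rho^{2-k})$. Hence $\Sigma$ is nondegenerate.

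Let $\nu$ be the unit normal in $\R^{p+q}$ and let $e_1,e_2$ span the additional directions. Then $\Lie s_y$ is spanned by
\[
e_0\wedge\nu+e_1\wedge e_2,\qquad e_0\wedge e_1+e_2\wedge\nu,\qquad e_0\wedge e_2+\nu\wedge e_1.
\]
The differences $\nu(y)-\nu(y')$ span $\R^{p+q}$. So $\Lie h(\Sigma)$ contains $e_i\wedge\R^{p+q}$ for $i=0,1,2$, and these generate $\Lie{so}(p+q+3)$. Apply Theorems \ref{thm:A} and \ref{thm:B}.
\end{proof}

\end{document}
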